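\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,enumerate,mathptmx,microtype}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand\conv{\operatorname{conv}}
\newcommand\inter{\operatorname{int}}
\newcommand\ca{\operatorname{ca}}
\newcommand\dep{\operatorname{dep}}
\newcommand\vol{\operatorname{vol}}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\eps{\varepsilon}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\RR{\mathbb{R}}
\newcommand\bc{\mathbf{c}}
\newcommand\be{\mathbf{e}}
\newcommand\bg{\mathbf{g}}
\newcommand\bp{\mathbf{p}}
\newcommand\bq{\mathbf{q}}
\newcommand\bu{\mathbf{u}}
\newcommand\bv{\mathbf{v}}
\newcommand\bw{\mathbf{w}}
\newcommand\bx{\mathbf{x}}
\newcommand\by{\mathbf{y}}
\newcommand\bz{\mathbf{z}}
\newcommand\bzero{\mathbf{0}}

\begin{document}

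\title{Deep lattice points beyond zonotopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beck and Schymura proved that a $d$-dimensional lattice zonotope with an interior lattice point has one whose coefficient of asymmetry is at most an optimal constant of order $d\log\log d$, and they asked what happens for symmetric lattice polytopes. We drop the zonotope hypothesis altogether. Our main result is that for arbitrary lattice polytopes of dimension $d\ge5$ the optimal constant is $s_d^2-2$, where $s_d$ is the $d$th Sylvester number. This value was suggested by Pikhurko; the best earlier bound was of order $d^2s_{2d+1}$. For symmetric lattice polytopes we show that the optimal constant is $K^{(1+o(1))2^d}$ for some $K>1$. As a by-product, we obtain the conjectured Zaks--Perles--Wills volume bound up to a factor of $2\cdot d!$.
\end{abstract}

\maketitle

\section{Introduction}

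We study how far from the boundary one can choose an interior lattice point of a lattice polytope. All our polytopes are full-dimensional, and we call a lattice polytope $P\subseteq\RR^d$ \emph{non-hollow} if $\inter(P)\cap\ZZ^d\neq\varnothing$. The position of a point $\bw\in\inter(P)$ is measured by its \emph{coefficient of asymmetry}
\[
\ca(P,\bw):=\min\{\lambda\ge1:\bw-P\subseteq\lambda(P-\bw)\}\,.
\]
For zonotopes, the problem is governed by the constant $1/w(d)$ of the Lonely Rabbit Problem, a discrete relative of the Lonely Runner Conjecture.

\begin{theorem}[{Beck \& Schymura~\cite[Theorem~1]{BS}}]\label{thm:BS}
Every non-hollow lattice zonotope $Z\subseteq\RR^d$ has an interior lattice point $\bw$ with $\ca(Z,\bw)\le w(d)-1\in\Theta(d\log\log d)$, and this constant is optimal.
\end{theorem}

As the constant cannot be lowered, it is the hypothesis that leaves room for improvement. Beck \& Schymura~\cite[Section~8.2]{BS} ask for the optimal constant $\nu_d$, or at least for its asymptotic behavior, when zonotopes are replaced by all \emph{symmetric} lattice polytopes, whose center need not be a lattice point. We determine the growth of $\log\nu_d$, and for $d\ge5$ we find the exact constant when there is no hypothesis on the shape at all.

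The answers involve the Sylvester sequence $2,3,7,43,1807,\dots$, given by $s_1=2$ and $s_{t+1}=1+s_1\cdots s_t$. Building on work of Hensley~\cite{Hensley} and Lagarias \& Ziegler~\cite{LZ}, Pikhurko~\cite{Pikhurko} gave a bound for arbitrary lattice polytopes that depends only on~$d$. The best such bound so far is
\begin{equation}\label{eq:old}
\ca(P,\bw)\le d(2d+1)(s_{2d+1}-1)-1\,,
\end{equation}
due to Averkov, Kr\"umpelmann \& Nill~\cite[Proof of Theorem~1.4]{AKN20}; we know of no better one for~$\nu_d$. The same authors obtained $(d+1)(s_{d+1}-1)-1$ for simplices~\cite{AKN20}, and the sharp value $s_{d+1}-2$ for polytopes with a single interior lattice point~\cite{AKN15}. The index $2d+1$ in~\eqref{eq:old} stems from a reduction to simplices of twice the dimension, and avoiding this doubling is singled out in~\cite{AKN20} as the major challenge of the area.

In the other direction, Pikhurko~\cite{Pikhurko} observed that the simplex
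\begin{equation}\label{eq:Bd}
B_d:=\conv\{s_1\be_1,\dots,s_d\be_d,-\be_d\}
\end{equation}
has exactly two interior lattice points, both with coefficient of asymmetry $s_d^2-2$. He suggested that it is extremal among simplices and among all lattice polytopes. Our main result confirms both suggestions for $d\ge5$.

\begin{theorem}\label{thm:main}
Let $P\subseteq\RR^d$ be a non-hollow lattice polytope.
\begin{enumerate}[(i)]
\item There is a point $\bw\in\inter(P)\cap\ZZ^d$ with $\ca(P,\bw)\le(d+1)(s_{d+1}-1)-1$.
\item If $d\ge5$, then there is a point $\bw\in\inter(P)\cap\ZZ^d$ with
\[
\ca(P,\bw)\le s_d^2-2\,,
\]
and no smaller constant has this property.
\end{enumerate}
\end{theorem}

Our proof of~(ii) does not cover $d=2,3,4$. The next result answers the asymptotic part of the question of Beck \& Schymura on the logarithmic scale. It shows that the almost linear growth in Theorem~\ref{thm:BS} is special to zonotopes and does not follow from symmetry. Write $E:=\lim_{d\to\infty}s_d^{1/2^d}=1.2640\dots$

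\begin{theorem}\label{thm:sym}
For every $d\ge2$,
\[
4s_{d-1}-5\le\nu_d\le2s_{d+1}-3\,.
\]
Moreover, the limit $K:=\lim_{d\to\infty}\nu_d^{1/2^d}$ exists, and $\sqrt E\le K\le E^2$.
\end{theorem}

Bounds like~\eqref{eq:old} were developed to estimate the volume of a lattice polytope with $k\ge1$ interior lattice points. The simplices of Zaks, Perles \& Wills~\cite{ZPW} have volume $(k+1)(s_d-1)^2/d!$, which is conjectured to be maximal for $d\ge3$. The case $d=3$ was recently completed in~\cite{LTTZ}. For simplices the conjecture is known up to a factor $d+1$, whereas the bound for general polytopes is $k\,(d(2d+1)(s_{2d+1}-1))^d$; see~\cite{AKN20}. Our method comes within a factor $2\cdot d!$ of the conjecture.

\begin{theorem}\label{thm:vol}
If $d\ge3$ and the lattice polytope $P\subseteq\RR^d$ has exactly $k\ge1$ interior lattice points, then $\vol(P)\le2k\,(s_d-1)^2$.
\end{theorem}

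Here is the plan. Section~\ref{sec:depth} expresses the coefficient of asymmetry through facets, and Section~\ref{sec:sylvester} provides the Diophantine tools. In Section~\ref{sec:minima} we move lattice points towards a prescribed point, which need not be integral. This avoids the doubling of the dimension, proves Theorem~\ref{thm:main}(i), and controls the successive minima of $P-P$. Section~\ref{sec:sharp} proves Theorem~\ref{thm:main}(ii) by forcing a counterexample to have the arithmetic structure of~$B_d$. Theorems~\ref{thm:sym} and~\ref{thm:vol} follow in Sections~\ref{sec:sym} and~\ref{sec:vol}, and Section~\ref{sec:outlook} lists what remains open.

\section{The Depth of a Point}\label{sec:depth}

It is convenient to work with the \emph{depth} $\dep(P,\bx):=1/(1+\ca(P,\bx))$. For $0<\tau<1$, we call $\bx$ \emph{$\tau$-deep} if $\bx\in\inter(P)$ and $\dep(P,\bx)\ge\tau$. For a facet $F$ of $P$, let $\ell_F$ be the affine function that vanishes on $F$ and maps $P$ onto $[0,1]$. We write $\Vol:=d!\vol$ for the normalized volume. The following facts are standard.

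\begin{proposition}\label{prop:depth}
Let $P\subseteq\RR^d$ be a lattice polytope.
\begin{enumerate}[(i)]
\item A point $\bx$ is $\tau$-deep if and only if $\bx\in\tau\bp+(1-\tau)P$ for all $\bp\in P$. For $\bx\in\inter(P)$, we have $\dep(P,\bx)=\min_F\ell_F(\bx)$.
\item If $\bc\in\inter(P)$ and $0<\eps\le1$, then every point of $\eps\bc+(1-\eps)P$ has depth at least $\eps\dep(P,\bc)$.
\item Let $\bv_1,\dots,\bv_d$ be affinely independent vertices of a facet $F$, let $\bv_0$ be a vertex with $\ell_F(\bv_0)=1$, and let $S=\conv\{\bv_0,\dots,\bv_d\}$. For every $\bx\in\inter(P)\cap\ZZ^d$, the number $\Vol(S)\,\ell_F(\bx)=\Vol(\conv\{\bx,\bv_1,\dots,\bv_d\})$ is a positive integer.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\tau=1/(1+\lambda)$, the condition $\bx-\bp\in\lambda(P-\bx)$ says that $\bx\in\tau\bp+(1-\tau)P$, that is, $\ell_F(\bx)\ge\tau\ell_F(\bp)$ for all $F$. This gives~(i), and~(ii) follows because each $\ell_F$ is nonnegative on~$P$. The two lattice simplices in~(iii) share a base, and the ratio of their heights is $\ell_F(\bx)$.
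\end{proof}

We apply~(ii) to two points. The centroid $\bg$ of $P$ satisfies $\ca(P,\bg)\le d$ by the Minkowski--Radon theorem (see~\cite{Gruenbaum}), so that $\dep(P,\bg)\ge\frac1{d+1}$. If $P$ is symmetric about $\bc$, then $\ell_F(\bc)=\frac12$ for all $F$, and so for $\tau\le\frac12$ the set of $\tau$-deep points is
\begin{equation}\label{eq:symdeep}
\bc+(1-2\tau)(P-\bc)\,.
\end{equation}

\section{Diophantine Approximation and Sylvester Numbers}\label{sec:sylvester}

Put $N_t:=s_1\cdots s_t=s_{t+1}-1$, with $N_0=1$. The Sylvester numbers are pairwise coprime, and
\[
\frac1{s_1}+\dots+\frac1{s_t}=1-\frac1{N_t}\,.
\]
The tools of this section are essentially known. The first is Averkov's argument for his product-sum inequalities~\cite{Averkov}, which refines approximation lemmas from~\cite{Hensley,LZ}.

\begin{proposition}\label{prop:jump}
Let $b_1,\dots,b_t>0$ satisfy $0<1-b_1-\dots-b_t<b_1\cdots b_t$. Then there are integers $m_1,\dots,m_t$ with sum $m\ge1$ such that $(m+1)b_i>m_i$ for all $i$.
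\end{proposition}

\begin{proof}
The linear forms $m_i-b_i(m_1+\dots+m_t)$, for $1\le i\le t$, have determinant $1-b_1-\dots-b_t$. By Minkowski's first theorem, some nonzero integer vector satisfies $|m_i-b_im|<b_i$ for all $i$. Since $b_i<1$, its sum $m$ is nonzero, and we may change signs to get $m\ge1$.
\end{proof}

The second tool is an identity. Given reals $a_1,\dots,a_n$ and $b_1,\dots,b_n$, write $D_t:=\sum_{i\le t}(a_i-b_i)$. The function $f(z):=\log z-1+1/z$ decreases on $(0,1]$, increases on $[1,\infty)$, and vanishes at~$1$. If all $a_i,b_i$ are positive, then $\log(b_i/a_i)=f(b_i/a_i)-(D_i-D_{i-1})/b_i$, and summation by parts gives
\begin{equation}\label{eq:abel}
\log\frac{b_1\cdots b_n}{a_1\cdots a_n}+\frac{D_n}{b_n}
=\sum_{i=1}^nf\Big(\frac{b_i}{a_i}\Big)+\sum_{t=1}^{n-1}D_t\Big(\frac1{b_{t+1}}-\frac1{b_t}\Big)\,.
\end{equation}
Part~(i) below comes from the theory of unit fractions~\cite{IK,Sound} and was used for lattice polytopes in~\cite{Ambro,AKN15}. Part~(ii) is a majorization inequality. We derive both from~\eqref{eq:abel}, which will also yield a stability statement in Section~\ref{sec:sharp}.

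\begin{proposition}\label{prop:sylv}
Let $b_1\ge\dots\ge b_n\ge0$.
\begin{enumerate}[(i)]
\item If $b_1\cdots b_t\le1-b_1-\dots-b_t$ for $1\le t\le n$, then $b_1+\dots+b_t\le1-1/N_t$ for $1\le t\le n$.
\item If $0\le\theta<1/N_{n-1}$ and $b_{t+1}+\dots+b_n\ge1/N_t-\theta$ for $0\le t<n$, then
\[
b_1\cdots b_n\ge\frac1{N_{n-1}}\Big(\frac1{N_{n-1}}-\theta\Big)\,.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take $a_i=1/s_i$, so that the claim reads $D_t\ge0$. If it fails, we may assume that it fails first at $t=n$. Then $b_n>0$, and~\eqref{eq:abel} gives $b_1\cdots b_n>1/N_n>1/N_n+D_n=1-b_1-\dots-b_n$, a contradiction.

(ii) Take $a_i=1/s_i$ for $i<n$, and $a_n=1/N_{n-1}-\theta$. The hypothesis says that $D_t\ge D_n$ for $0\le t<n$; in particular, $D_n\le0$ and $b_n>0$. Hence the right side of~\eqref{eq:abel} is at least $D_n(1/b_n-1/b_1)\ge D_n/b_n$, and so $b_1\cdots b_n\ge a_1\cdots a_n$.
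\end{proof}

\section{Deep Lattice Points and Successive Minima}\label{sec:minima}

We first show that a non-hollow lattice polytope can be shrunk by a definite amount, towards any interior point, without losing all its lattice points.

\begin{proposition}\label{prop:shrink}
Let $P\subseteq\RR^d$ be a non-hollow lattice polytope and let $\bc\in\inter(P)$. Let $\eps\in(0,1]$ be maximal such that $\eps\bc+(1-\eps)P$ contains a lattice point $\bx$. Then $\eps\ge1/N_d$. If $\eps<1$, then $\bx$ is a convex combination
\[
\bx=\eps\bc+b_1\bv_1+\dots+b_d\bv_d\qquad\text{with}\qquad b_1,\dots,b_d\ge\frac1{N_{d-1}}-\eps\,,
\]
where $\bv_1,\dots,\bv_d$ are affinely independent vertices of a facet of $P$.
\end{proposition}

\begin{proof}
Assume that $\eps<1$. By maximality, $\bx=\eps\bc+(1-\eps)\bp$ for a boundary point $\bp$. Carath\'eodory's theorem in a facet containing $\bp$ gives a convex combination of the stated form with $b_1\ge\dots\ge b_d\ge0$.

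Suppose that $b_1\cdots b_t>1-b_1-\dots-b_t$ for some $t$. The right side is at least $\eps>0$, so Proposition~\ref{prop:jump} applies. The lattice point $(m+1)\bx-\sum_{i\le t}m_i\bv_i$ is then a convex combination of $\bc,\bv_1,\dots,\bv_d$ in which $\bc$ has coefficient $(m+1)\eps>\eps$, a contradiction. Thus Proposition~\ref{prop:sylv}(i) applies. For $t=d$ it gives $\eps\ge1/N_d$, and for $t=d-1$ it gives $b_d+\eps\ge1/N_{d-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Take $\bc=\bg$. By Proposition~\ref{prop:depth}(ii), the resulting lattice point has depth at least $1/((d+1)N_d)$.
\end{proof}

From now on, $\lambda_1\le\dots\le\lambda_d$ denote the successive minima of $P-P$ with respect to $\ZZ^d$. The Brunn--Minkowski inequality and Minkowski's second theorem (see~\cite{Gruber}) give
\begin{equation}\label{eq:mink}
2^d\vol(P)\le\vol(P-P)\le\frac{2^d}{\lambda_1\cdots\lambda_d}\,.
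\end{equation}
We now apply Proposition~\ref{prop:shrink} to projections of $P$ and round in the fibers. Such rounding is familiar from covering radii~\cite{KL} and from lonely runner zonotopes~\cite{BCS}.

\begin{proposition}\label{prop:minima}
Let $P\subseteq\RR^d$ be a non-hollow lattice polytope with centroid $\bg$. Let $1\le j\le d$, let $\theta>0$, and let $n_1,\dots,n_j$ be positive integers with
\[
\sigma:=\theta+n_1\lambda_1+\dots+n_j\lambda_j\le\frac1{N_{d-j}}\,.
\]
Then $\theta\bg+(1-\theta)P$ contains at least $n_1\cdots n_j$ lattice points.
\end{proposition}

\begin{proof}
Choose linearly independent lattice vectors $\bu_i=\lambda_i(\bp_i'-\bp_i)$, for $1\le i\le j$, with $\bp_i,\bp_i'\in P$. Let $L$ be their span, and put
\[
\bc:=\frac1\sigma\Big(\theta\bg+\sum_{i=1}^jn_i\lambda_i\bp_i\Big)\in\inter(P)\,.
\]
The image of $P$ in $\RR^d/L$ is a non-hollow lattice polytope with respect to the image of $\ZZ^d$. By Proposition~\ref{prop:shrink}, there is a point $\bp\in P$ such that $\by:=\sigma\bc+(1-\sigma)\bp$ lies in $\ZZ^d+L$; for $j=d$ this is trivial. Hence there are at least $n_1\cdots n_j$ lattice points of the form $\by+\sum_i\tau_i\bu_i$ with $0\le\tau_i<n_i$. Each of them equals
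\[
\theta\bg+\sum_{i=1}^j\lambda_i\big((n_i-\tau_i)\bp_i+\tau_i\bp_i'\big)+(1-\sigma)\bp\ \in\ \theta\bg+(1-\theta)P\,.\qedhere
\]
\end{proof}

\section{Deep Lattice Points in Arbitrary Lattice Polytopes}\label{sec:sharp}

This section proves Theorem~\ref{thm:main}(ii). Fix $d\ge5$ and abbreviate
\begin{gather*}
r:=s_{d-2}\,,\qquad s:=s_{d-1}=r^2-r+1\,,\qquad N:=N_{d-1}=s^2-s\,,\\
\gamma_0:=\frac1{s_d^2-1}=\frac1{N(N+2)}\,,\qquad R:=0.36\,s\,,\qquad\eta:=R\gamma_0\,,\qquad\rho:=\frac{dR}{N+1-dR}\,.
\end{gather*}
Note that $\gamma_0<1/N_d$. We have $r\ge7$ and $d\le\frac57r$, hence $s\ge43$ and $(d+1)(d+2)\le s-1$. This yields the estimates
\begin{gather}
\eta<\frac{0.37}{sN}\,,\qquad1+sR<0.4N\,,\qquad(d+1)\big(1+(d+2)R\big)<N\,,\label{eq:num1}\\
0<\rho<\frac9{35r-44}<\min\Big\{0.045,\frac1{3r}\Big\}\,,\qquad\frac{2d}{s-2}<\frac14\,.\label{eq:num2}
\end{gather}

\emph{We assume throughout this section that $P\subseteq\RR^d$ is a non-hollow lattice polytope without a $\gamma_0$-deep lattice point}, and we derive a contradiction.

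Given a simplex $S=\conv\{\bv_0,\dots,\bv_d\}$ as in Proposition~\ref{prop:depth}(iii), we write $q_0,\dots,q_d$ for the barycentric coordinates of a point $\bq\in\RR^d$ with respect to $S$. Thus $q_0=\ell_F(\bq)$, and $0\le p_0\le1$ for $\bp\in P$. Since $S\subseteq P$, Proposition~\ref{prop:depth}(i) shows:
\begin{equation}\label{eq:crit}
\text{if $q_j\ge\gamma_0p_j$ for all $\bp\in P$ and all $0\le j\le d$, then $\bq$ is $\gamma_0$-deep.}
\end{equation}
The first step is to find a simplex $S$ that is not much smaller than $P$.

\begin{proposition}\label{prop:simplex}
We can choose $S$ such that $|p_i|\le R$ for all $\bp\in P$ and $1\le i\le d$, and such that some lattice point $\bq$ satisfies $q_0>0$ and $q_1,\dots,q_d\ge\eta$.
\end{proposition}

\begin{proof}
Put $\theta:=(d+1)\gamma_0$. All points of $\theta\bg+(1-\theta)P$ are $\gamma_0$-deep, so none is a lattice point. Proposition~\ref{prop:minima} gives $\lambda_1+\dots+\lambda_j>1/N_{d-j}-\theta$ for all $j$, and so by Proposition~\ref{prop:sylv}(ii),
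\[
\lambda_1\cdots\lambda_d\ge\frac1N\Big(\frac1N-\theta\Big)=\frac{N+1-d}N\,\gamma_0>\frac{\gamma_0}{1.01}\,.
\]
Every simplex $T$ satisfies $\vol(T-T)=\binom{2d}d\vol(T)$; see~\cite{RS}. For $T\subseteq P$ we thus get from~\eqref{eq:mink} that
\[
\Vol(T)<\frac{1.01\,c_d}{\gamma_0}<\frac R{\gamma_0}\,,\qquad\text{where }c_d:=2^d\,d!\Big/\binom{2d}d\,.
\]
The last inequality holds for $d=5$, where $c_5<15.24$ and $R=15.48$. It persists for larger $d$ because $c_{d+1}/c_d=(d+1)^2/(2d+1)<d<s_d/s_{d-1}$. Up to sign, barycentric coordinates are ratios of simplex volumes, so for every choice of $S$,
\begin{equation}\label{eq:coord}
|p_i|\le\frac R{\gamma_0\Vol(S)}\qquad\text{for all }\bp\in P\text{ and }1\le i\le d\,.
\end{equation}

Now let $\bq=\eps\bg+\sum_ib_i\bv_i$ be the lattice point given by Proposition~\ref{prop:shrink} for $\bc=\bg$; here $\eps<\theta$. Complete $\bv_1,\dots,\bv_d$ to a simplex $S$ as in Proposition~\ref{prop:depth}(iii). Then $0<q_0=\eps g_0<\theta$, so $\Vol(S)\ge1/q_0>1/\theta$, and~\eqref{eq:coord} gives $|p_i|\le(d+1)R$ on $P$. Applying this to $\bg$ and using~\eqref{eq:num1}, we find for $1\le i\le d$ that
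\[
q_i=b_i+\eps g_i\ge\frac1N-\theta\big(1+(d+1)R\big)=\gamma_0\big(N+2-(d+1)-(d+1)^2R\big)\ge(d+1)\eta\,.
\]
Hence $q_i\ge\gamma_0p_i$ for all $\bp\in P$ and $i\ge1$. As $\bq$ is not $\gamma_0$-deep,~\eqref{eq:crit} forces $q_0<\gamma_0$. Therefore $\Vol(S)>1/\gamma_0$, and~\eqref{eq:coord} improves to $|p_i|\le R$.
\end{proof}

Fix this simplex. Let $\gamma>0$ be the largest value of $q_0$ among the lattice points with $q_1,\dots,q_d\ge\eta$. Then $\gamma<\gamma_0$ by~\eqref{eq:crit}, and
\begin{equation}\label{eq:star}
\text{no lattice point $\bq$ satisfies $q_0>\gamma$ and $q_1,\dots,q_d\ge\eta$.}
\end{equation}
Let $\bx$ be a vertex of the convex hull of the finitely many maximizers, and relabel $\bv_1,\dots,\bv_d$ so that $x_1\ge\dots\ge x_d$. Define
\[
\delta_j:=\frac1{s_j}-x_j\quad\text{for }1\le j<d\qquad\text{and}\qquad\delta_d:=\frac1N-x_d\,,
\]
so that $\delta_1+\dots+\delta_d=\gamma$. The second step shows that these deviations are small. It uses product-sum inequalities for shifted coordinates, an idea taken from~\cite{AKN20}.

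\begin{proposition}\label{prop:stable}
The points $\bx,\bv_1,\dots,\bv_d$ form an affine basis of $\ZZ^d$. Moreover,
\[
\gamma>0.95\,\gamma_0\,,\qquad\delta_j<\frac5{6sN}\quad\text{for }1\le j<d\,,\qquad\text{and}\qquad\delta_d<\frac2{5sN}\,.
\]
\end{proposition}

\begin{proof}
Put $b_i:=x_i-\eta\ge0$ and $D_t:=\sum_{i\le t}(1/s_i-b_i)$. If $b_1\cdots b_t>1-b_1-\dots-b_t$ for some $t$, then Proposition~\ref{prop:jump} yields a lattice point $(m+1)\bx-\sum_{i\le t}m_i\bv_i$ that violates~\eqref{eq:star}. So $D_t\ge0$ for all $t$, by Proposition~\ref{prop:sylv}(i). Since $b_1+\dots+b_d=1-\gamma-d\eta$, we get
\[
D_d=\gamma+d\eta-\frac1{N_d}<d\eta\qquad\text{and}\qquad b_d\ge\frac1N-\gamma-d\eta>(N+1-dR)\gamma_0>0\,.
\]
In particular, $D_d/b_d<\rho$.

Next we claim that $\Vol(S)\,b_1\cdots b_d\le1$. Otherwise Minkowski's first theorem gives a nonzero lattice vector $\bu=\sum_{i=1}^d\tau_i(\bv_i-\bv_0)$ with $|\tau_i|\le b_i$. Both points $\bx\pm\bu$ have their coordinates $1,\dots,d$ at least $\eta$. By~\eqref{eq:star}, both have zeroth coordinate $\gamma$, contradicting the choice of $\bx$ as a vertex. Together with Proposition~\ref{prop:depth}(iii), this gives
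\[
b_1\cdots b_d\le\frac1{\Vol(S)}\le\gamma<\frac1{N_d}\,.
\]
Now use~\eqref{eq:abel} with $a_i=1/s_i$. Its right side is nonnegative, so $b_1\cdots b_d>e^{-\rho}/N_d>0.95/N_d$. Thus $\gamma>0.95\,\gamma_0$, and the integer $\Vol(S)\gamma$ equals $1$. This means that $\bx,\bv_1,\dots,\bv_d$ is an affine lattice basis. Moreover, the logarithm in~\eqref{eq:abel} is negative, so
\begin{equation}\label{eq:stab}
\sum_{i=1}^df(s_ib_i)+\sum_{t=1}^{d-1}D_t\Big(\frac1{b_{t+1}}-\frac1{b_t}\Big)<\frac{D_d}{b_d}<\rho\,,
\end{equation}
where all summands are nonnegative. As $f(\frac34)=0.0456\dots$ and $f(\frac75)=0.0507\dots$ exceed $\rho$, we obtain $\frac34<s_ib_i<\frac75$ for all $i$. Hence $1/b_i-1/b_{i-1}>\frac57s_i-\frac43s_{i-1}$. This equals $1$ for $i=3$ and exceeds $0.49\,s_i$ for $i\ge4$. By~\eqref{eq:num2} and~\eqref{eq:stab},
\begin{equation}\label{eq:D}
D_2<0.045\qquad\text{and}\qquad s_iD_{i-1}<\frac{0.7}r\quad\text{for }4\le i\le d\,.
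\end{equation}

We now prove that
\begin{equation}\label{eq:lower}
\delta_i>-\frac\eta{s_i}\qquad\text{for }1\le i<d\,.
\end{equation}
Suppose that $i$ is the first index at which this fails, so that $s_ix_i-1\ge\eta$. The coefficients of
\[
\bq:=s_i\bx-\bv_i-\sum_{1\le j<i}\frac{s_i-1}{s_j}\,\bv_j
\]
are integers with sum $1$. This lattice point has $q_0>\gamma$ and $q_j\ge\eta$ for $j\ge i$. For $1\le j<i$, inequality~\eqref{eq:lower} gives $b_j<1/s_j$. So all summands of $D_{i-1}$ are positive, whence $\delta_j\le D_{i-1}$ and
\[
q_j=\frac1{s_j}-s_i\delta_j\ge\frac1{s_j}-s_iD_{i-1}\,.
\]
By~\eqref{eq:D}, this exceeds $\frac13-0.315>\eta$ if $i=3$, and it exceeds $0.3/r>\eta$ if $i\ge4$. If $i=2$, then directly $q_1=3x_1-1\ge3x_2-1\ge\eta$, and if $i=1$ there is nothing to check. In each case $\bq$ violates~\eqref{eq:star}, which proves~\eqref{eq:lower}.

For the last coordinate, note that $b_d/b_{d-1}<28s/(15s_d)<2/s$. The term $t=d-1$ of~\eqref{eq:stab} therefore gives $(1-2/s)D_{d-1}<D_d$, and so
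\[
b_d-\frac1{s_d}=D_{d-1}-D_d<\frac{2}{s-2}\,d\eta<\frac\eta4\,.
\]
Thus $\delta_d>\frac1N-\frac1{s_d}-\frac54\eta>\gamma-\frac54\eta$. We combine this and~\eqref{eq:lower} with $\sum_j\delta_j=\gamma$ and $\sum_j1/s_j<1$. The result is $\delta_j<\frac94\eta$ for $j<d$, and $\delta_d<\gamma+\eta<1.07\,\eta$. The stated bounds now follow from~\eqref{eq:num1}.
\end{proof}

In the last step, integrality turns these estimates into exact values.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
By Proposition~\ref{prop:stable}, the lattice points are the points $\bq=k\bx-\sum_{j=1}^dm_j\bv_j$ with integers satisfying $k-\sum_jm_j=1$. Their coordinates are
\begin{equation}\label{eq:points}
q_0=k\gamma\,,\qquad q_j=\frac k{s_j}-m_j-k\delta_j\quad(1\le j<d)\,,\qquad q_d=\frac kN-m_d-k\delta_d\,.
\end{equation}
For $\bq=\bv_0$ we have $k=1/\gamma$, which shows that $\delta_j\in\frac\gamma{s_j}\ZZ$ for $j<d$.

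We use two kinds of lattice points. The first is the point $\bw$ with $k=N+1$ and
\[
w_0=(N+1)\gamma\,,\qquad w_j=\frac1{s_j}-(N+1)\delta_j\quad(1\le j<d)\,,\qquad w_d=\frac1N-(N+1)\delta_d\,.
\]
By Proposition~\ref{prop:stable}, it satisfies $\gamma_0<w_0<1/N$ and $w_j>1/(9s)>\eta$ for $1\le j<d$.

For the second kind, fix $1\le i<d$. Let $k$ be divisible by $s_i$ and congruent to $1$ modulo $s_j$ for all other $j<d$. These conditions determine a residue class modulo $N$, so we may choose $k$ in any half-open interval of length $N$. With $m_j=\lfloor k/s_j\rfloor$ for $j<d$, we get a lattice point $\bq$ with
\begin{equation}\label{eq:second}
q_0=k\gamma\,,\qquad q_i=-k\delta_i\,,\qquad q_d=\frac1{s_i}+\frac1N-k\delta_d\,,\qquad q_j=\frac1{s_j}-k\delta_j\quad\text{otherwise.}
\end{equation}

\smallskip\noindent\emph{Claim 1: $\delta_i\ge0$ for all $i<d$.}
Otherwise $\delta_i\le-\gamma/s_i$. Take $\bq$ as in~\eqref{eq:second} with $0.4\,ss_i\le k<0.4\,ss_i+N$. Then $q_0>\gamma$ and $q_i\ge0.4\,s\gamma>\eta$. Since $k<2N$, Proposition~\ref{prop:stable} gives $q_d>\frac1{5s}$, and $q_j>\frac1r-\frac5{3s}>\frac1s$ for $1\le j\le d-2$ with $j\ne i$. If $i\ne d-1$, then $k<N+0.4\,sr\le\frac{16}{15}N$, and so $q_{d-1}>\frac1{9s}$. All these bounds exceed $\eta$, contradicting~\eqref{eq:star}.

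\smallskip\noindent\emph{Claim 2: $\delta_1=\dots=\delta_{d-1}=0$ and $\delta_d=\gamma$.}
Otherwise some $\delta_j$ with $j<d$ is at least $\gamma/s$, and so $\delta_d\le(1-1/s)\gamma$ by Claim~1. Then $w_d\ge1/N-(1-1/s)w_0>1/(sN)>\eta$, and $\bw$ violates~\eqref{eq:star}.

\smallskip\noindent\emph{Claim 3: $p_i\ge0$ for all $\bp\in P$ and $1\le i<d$.}
Otherwise some vertex $\bz$ of $P$ has $z_i<0$, and then $z_i\le-1/s$ by~\eqref{eq:points} and Claim~2. Take $\bq$ as in~\eqref{eq:second} with $N\le k<2N$, and let $\bp\in P$ be arbitrary. By Proposition~\ref{prop:simplex} and~\eqref{eq:num1},
\[
q_j-\gamma_0p_j-s\eta z_j\ \ge\
\begin{cases}
N\gamma-(1+sR)\gamma_0>0&\text{if }j=0,\\
-\eta+\eta=0&\text{if }j=i,\\
\frac1s-\frac1N-(1+sR)\eta>0&\text{otherwise.}
\end{cases}
\]
Hence $\bq\in\gamma_0\bp+s\eta\bz+(1-\gamma_0-s\eta)S\subseteq\gamma_0\bp+(1-\gamma_0)P$. So $\bq$ is $\gamma_0$-deep, a contradiction.

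\smallskip
By Claim~3, every $\bp\in P$ has $p_0,\dots,p_{d-1}\ge0$ and thus $p_d\le1$. By Claim~2,
\[
w_d=\frac1N-(N+1)\gamma>\frac1N-(N+1)\gamma_0=\gamma_0\,.
\]
Therefore $w_j\ge\gamma_0p_j$ for all $\bp\in P$ and $0\le j\le d$, and $\bw$ is $\gamma_0$-deep by~\eqref{eq:crit}. This contradicts our standing assumption and proves the bound $1/\gamma_0-1=s_d^2-2$.

For sharpness we recall Pikhurko's computation for the simplex $B_d$ in~\eqref{eq:Bd}. The first $d-1$ entries of an interior lattice point are positive integers $n_i$ with $\sum_{i<d}n_i/s_i<1$, so they all equal $1$. The last entry then lies strictly between $-1/N$ and $1+1/N$, so it is $0$ or $1$. In both cases the smallest barycentric coordinate is $1/(N(N+2))=\gamma_0$.
\end{proof}

\section{Deep Lattice Points in Symmetric Lattice Polytopes}\label{sec:sym}

We turn to Theorem~\ref{thm:sym}. The lower bound comes from a slanted prism over a crosspolytope.

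\begin{proposition}\label{prop:prism}
For $d\ge2$, the symmetric lattice polytope
\[
P_d:=\conv\{\pm\be_1,\pm s_1\be_2,\dots,\pm s_{d-2}\be_{d-1}\}+[\bzero,(1,\dots,1,2)^\intercal]\subseteq\RR^d
\]
is non-hollow, and the smallest coefficient of asymmetry of its interior lattice points is $4s_{d-1}-5$.
\end{proposition}

\begin{proof}
The center of $P_d$ is $\bc=(\frac12,\dots,\frac12,1)^\intercal$, and interior lattice points have last entry $1$. For a lattice point $\bw=(n_0,\dots,n_{d-2},1)^\intercal$, the norm of $\bw-\bc$ with unit ball $P_d-\bc$ is
\[
\Big|n_0-\frac12\Big|+\sum_{i=1}^{d-2}\frac1{s_i}\Big|n_i-\frac12\Big|\ \ge\ 1-\frac1{2N_{d-2}}\,,
\]
with equality when all $n_i$ vanish. By~\eqref{eq:symdeep}, the largest depth of a lattice point is $1/(4N_{d-2})$.
\end{proof}

The existence of the limit rests on a recursion, in which we put $\nu_0:=1$.

\begin{proposition}\label{prop:rec}
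For $d\ge2$, we have $\displaystyle1+\nu_d\le(d!)^2\prod_{t=0}^{d-1}(1+\nu_t)$.
\end{proposition}

\begin{proof}
Write $\tau_t:=1/(1+\nu_t)$. Let $P\subseteq\RR^d$ be a non-hollow lattice polytope that is symmetric about $\bc$, and let $\gamma$ be the largest depth of its interior lattice points. We need to bound $1/\gamma$. If $\gamma>\tau_t/2$ for some $t<d$, we are done, so assume the contrary.

Take linearly independent lattice vectors $\bu_i\in\lambda_i(P-P)=2\lambda_i(P-\bc)$, and let $L$ be the span of $\bu_1,\dots,\bu_j$. The image of $P$ in $\RR^d/L$ is symmetric and non-hollow. By~\eqref{eq:symdeep}, the set $\ZZ^d+L$ therefore meets $\bc+(1-2\tau_{d-j})(P-\bc)$; this also holds for $j=d$. Adding a combination of $\bu_1,\dots,\bu_j$ with coefficients in $[-\frac12,\frac12]$, we find a lattice point in $\bc+(1-2\tau_{d-j}+j\lambda_j)(P-\bc)$. Hence $2\gamma\ge2\tau_{d-j}-j\lambda_j$, and so $\lambda_j\ge\tau_{d-j}/j$. Proposition~\ref{prop:depth} and~\eqref{eq:mink} now give
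\[
\frac1\gamma\le\Vol(P)\le\frac{d!}{\lambda_1\cdots\lambda_d}\le\frac{(d!)^2}{\tau_0\cdots\tau_{d-1}}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
The lower bound is Proposition~\ref{prop:prism}. Applied to the center, Proposition~\ref{prop:shrink} gives a lattice point of depth at least $1/(2N_d)$, so $\nu_d\le2N_d-1=2s_{d+1}-3$.

Put $A_d:=2^{-d}\sum_{t=0}^d\log(1+\nu_t)$. Proposition~\ref{prop:rec} says that $A_d\le A_{d-1}+2^{1-d}\log d!$. The error terms are summable and $A_d\ge0$, so $A_d$ converges. Hence so does $2^{-d}\log(1+\nu_d)=A_d-\frac12A_{d-1}$. Thus $K$ exists, and the two bounds on $\nu_d$ give $\sqrt E\le K\le E^2$.
\end{proof}

\section{The Volume of Non-hollow Lattice Polytopes}\label{sec:vol}

Proposition~\ref{prop:minima} also counts lattice points, and this leads to the volume bound.

\begin{proof}[Proof of Theorem~\ref{thm:vol}]
Letting $\theta\to0$ in Proposition~\ref{prop:minima}, we see that for positive integers $n_i$,
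\begin{equation}\label{eq:count}
n_1\cdots n_j>k\qquad\Longrightarrow\qquad n_1\lambda_1+\dots+n_j\lambda_j\ge\frac1{N_{d-j}}\,.
\end{equation}
Start with the list $\lambda_1,\dots,\lambda_d$ and double a currently smallest entry, $\lfloor\log_2k\rfloor+1$ times in a row. We arrive at entries $n_i\lambda_i$ with $k<n_1\cdots n_d\le2k$. Let $\mu$ be the smallest of them, and let $\sigma_j$ be the sum of the $j$ smallest. We claim that $\sigma_j\ge1/N_{d-j}$ for all $j$.

Every entry that has been doubled is at most $2\mu$. So the entries not exceeding $2\mu$ are exactly those with $\lambda_i\le2\mu$, say those with $i\le h$, and $n_i=1$ for $i>h$. For $j\ge h$, the claim thus follows from~\eqref{eq:count}. For $j<h$, we use $d\ge3$ to get
\[
\sigma_{j+1}\le\sigma_j+2\mu\le\Big(1+\frac2j\Big)\sigma_j\le s_{d-j}\,\sigma_j\,,
\]
and the claim follows by downward induction.

Proposition~\ref{prop:sylv}(ii) with $\theta=0$ now gives $\prod_in_i\lambda_i\ge1/N_{d-1}^2$. By~\eqref{eq:mink}, we conclude that $\vol(P)\le1/(\lambda_1\cdots\lambda_d)\le2kN_{d-1}^2$.
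\end{proof}

\section{Outlook and Questions}\label{sec:outlook}

Two gaps remain, one for each class of polytopes that we considered.

\subsection{Small dimensions}
The bound $s_d^2-2$ is elementary for $d=1$. For $d=2,3,4$, the loss in Minkowski's second theorem is too large for Proposition~\ref{prop:simplex}, and we only have Theorem~\ref{thm:main}(i). Pikhurko's computations~\cite{Pikhurko} support the value $s_d^2-2$ for triangles and tetrahedra.

\begin{question}
Does Theorem~\ref{thm:main}(ii) hold for $d=2,3,4$?
\end{question}

\subsection{The constant for symmetric lattice polytopes}
Theorem~\ref{thm:sym} places $K$ between $1.124$ and $1.598$, but we have determined neither $K$ nor the exact value of $\nu_d$. Already for $d=4$, the prism $P_d$ gives $\nu_4\ge23$, compared with $w(4)-1=11$ for zonotopes.

\begin{question}
Is $K=\sqrt E$? Are the prisms $P_d$ extremal for all large $d$?
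\end{question}

\end{document}
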